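\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dR}{\mathrm{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Vorst's Conjecture}

\theoremstyle{definition}
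\newtheorem{defn}[equation]{Definition}
\newtheorem{hyp}[equation]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Differential forms and the bound in Vorst's conjecture]
{Differential forms, $cdh$-cohomology and the bound in Vorst's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a normal affine variety of characteristic zero is smooth in
codimension $2n$ if its $cdh$-differentials of degree at most $n$ have no
higher cohomology and all come from K\"ahler differentials. This bound is
sharp. We deduce that, for $n\ge2$, a $K_n$-regular quasi-excellent
$\Q$-algebra is regular in codimension $2n$. Thus, in characteristic zero,
the number $d+1$ in Vorst's conjecture can be replaced by
$\max(2,\lceil d/2\rceil)$. In particular, $K_2$-regularity is equivalent to
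regularity up to dimension four. We also show that a $K_1$-regular normal
affine surface is smooth.
\end{abstract}

\maketitle

\section*{Introduction}

Singularities obstruct the homotopy invariance of algebraic $K$-theory.
A ring $R$ is said to be $K_n$-regular if $K_n(R)=K_n(R[t_1,\dots,t_r])$ for
every $r$. Regular rings are $K_n$-regular for all $n$. At the other extreme,
Weibel conjectured that every Noetherian ring of dimension $d$ is
$K_{-d}$-regular. Corti\~nas, Haesemeyer, Schlichting and Weibel proved this
for varieties of characteristic $0$ in \cite{CHSW}, and Kerz, Strunk and Tamme
proved it in general in \cite{KST18}. One would like to know how large $n$
must be before $K_n$-regularity rules out singularities. Vorst proposed the
following answer in 1979, and verified it for curves \cite{Vorst}.

\begin{conj}\label{conj:vorst}
Let $R$ be a ring of dimension $d$, essentially of finite type over a field.
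If $R$ is $K_{d+1}$-regular, then $R$ is regular.
\end{conj}

In characteristic $0$ this was proved in \cite{CHW} by the methods of
\cite{CHSW}, and extended to excellent rings in \cite{KST21}. For perfect
fields of positive characteristic, see \cite{GH} and \cite{KST21}. The number
$d+1$ is optimal for curves. Whether it is optimal in any higher dimension has
been an open question; see \cite{HW} and \cite{HHW}. We show that in
characteristic $0$ it never is, and that it is too large by a factor of at
least about two.

\begin{thm}\label{thm:K-intro}
Let $R$ be a quasi-excellent $\Q$-algebra. Then (see \ref{thm:K}):
\begin{enumerate}
\item if $R$ is $K_n$-regular and $n\ge2$, then $R$ is regular in
codimension $2n$;
\item if $R$ is normal and $K_1$-regular, then $R$ is regular in
codimension $2$;
\item if $R$ has dimension $d$ and is $K_n$-regular for
$n=\max(2,\lceil d/2\rceil)$, then $R$ is regular.
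\end{enumerate}
\end{thm}

Conjecture \ref{conj:vorst} gives $n-1$ in place of $2n$ in (1). For rings of
dimension at most $4$, part (3) is best possible: $K_2$-regularity is
equivalent to regularity, and in positive dimension $K_1$-regularity is not.

Earlier improvements of Vorst's bound concern special singularities.
Haesemeyer and Weibel \cite{HW} proved that $K_2$-regular affine varieties are
normal, and that a $K_n$-regular local complete intersection is regular in
codimension $2n-2$. Shen \cite{Shen} then showed that $K_2$-regular affine
local complete intersections are smooth. The same conclusion was obtained for
affine toric varieties by Haesemeyer and Henderson-Walshe \cite{HHW}, and,
already under $K_1$-regularity, for finite quotient singularities by Satriano
and Shen \cite{SS}. Theorem \ref{thm:K-intro} makes no assumption on the type
of singularity. It does not decide whether $K_2$-regularity implies regularity
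in all dimensions, and our method does not apply in positive characteristic.

We deduce Theorem \ref{thm:K-intro} from a result about $cdh$-cohomology. On a
smooth variety the Zariski and $cdh$-cohomology of $\Omega^p$ agree; this is
\cite[6.3]{CHSW} for $p=0$ and \cite[2.5]{CHW} in general. We prove a sharp
converse.

\begin{thm}\label{thm:cdh-intro}
Let $X=\Spec(R)$ be reduced and essentially of finite type over a field $F$ of
characteristic $0$, and let $n\ge1$. Suppose that for all $p\le n$:
\begin{enumerate}
\item $\Omega^p_{R/F}\to H^0_{cdh}(X,\Omega^p_{/F})$ is surjective;
\item $H^q_{cdh}(X,\Omega^p_{/F})=0$ for $q>0$.
\end{enumerate}
If $X$ is normal, or if $\Omega^1_{R/F}$ is torsion-free, then $X$ is smooth
in codimension $2n$ (see \ref{thm:cdh}).
\end{thm}

An ordinary double point of dimension $2n+1$ satisfies the hypotheses. In the
language of \cite{SVV}, the theorem implies that the singular locus of a
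variety with strict-$n$-Du Bois singularities has codimension at least $2n+1$.
This was known for local complete intersections, by Hodge module methods
\cite{MOPW,MP}. For general varieties the inequality is imposed in \cite{SVV}
as a part of the definition of $n$-Du Bois singularities.

Our main tool is duality for forms of middle degree. Consider an isolated
singularity of dimension $d$ and multiplicity $e$. A K\"ahler $p$-form
vanishes to order at least $p$ at the singular point, in the logarithmic
sense. If $d\le2n$, the modules of forms of degrees $\lfloor d/2\rfloor$ and
$\lceil d/2\rceil$ turn out to be dual over a Noether normalization, and
duality converts the lower bound on orders into an upper bound. This
determines the module of $\lceil d/2\rceil$-forms on the tangent cone. An
Euler characteristic computation then produces $e$ independent cohomology
classes on the projectivized tangent cone, and we show that there is room for
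only one on each irreducible component. So the tangent cone is a union of $e$
linear spaces. They meet in codimension at least two, and purity of the branch
locus gives $e=1$.

Section~1 recalls the relation between $K$-regularity and $cdh$-cohomology.
In section~2 we compare forms on a singularity with forms on its tangent cone.
The duality argument occupies section~3, and the analysis of the tangent cone
section~4. Both theorems are proved in section~5.

\medskip
{\bf Notation}

Rings are commutative and contain $\Q$. A Noetherian ring $R$ is {\it regular
in codimension $c$} if $R_\fp$ is regular for every prime $\fp$ of height at
most $c$. An element of a module over a reduced Noetherian ring is {\it
torsion} if it vanishes at all generic points. For a subfield $k$ of the
ground field $F$, we write $\Omega^p_{/k}$ for the presheaf of K\"ahler
$p$-forms over $k$, and $H^q_{cdh}(R,\Omega^p_{/k})$ for the cohomology of its
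$cdh$-sheafification on $\Spec(R)$. The exterior derivative is $\dd$; the
letter $d$ is reserved for the dimension.

Let $x_1,\dots,x_d$ be elements of a ring and $N$ a module. The Koszul cochain
complex is $N\otimes\Lambda^*$, where $\Lambda^*$ is the exterior algebra on
$\xi_1,\dots,\xi_d$ and the differential is multiplication by
\[
\varepsilon=\textstyle\sum_i x_i\xi_i .
\]
Its cohomology is $H^j(x;N)$. For $I\subset\{1,\dots,d\}$ we write $x_I$,
$\dd x_I$ and $\xi_I$ for the products over $I$, taken in increasing order.
We call the $T_I$ the {\it entries} of the cochain $T=\sum T_I\xi_I$. Local
cohomology with supports in the ideal $(x)=(x_1,\dots,x_d)$ is written
$H^j_{x}(N)$. The natural map $H^j(x;N)\to H^j_{x}(N)$ sends a cocycle $T$ to
the \v Cech cocycle $(T_I/x_I)$.

\section{$K$-regularity and $cdh$-differentials}

This section translates $K$-regularity into a statement about a resolution of
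singularities. The material is largely known. Throughout, $R$ is essentially
of finite type over a field $F$ of characteristic $0$, and $k$ is a subfield
of $F$.

Zariski and $cdh$-cohomology of $\Omega^p_{/k}$ agree on smooth $F$-schemes
\cite[2.5]{CHW}. Resolving singularities and arguing by induction on the
dimension, as in \cite[6.5]{CHSW}, one sees that the $R$-modules
$H^q_{cdh}(R,\Omega^p_{/k})$ commute with localization and, when $k=F$, with
extension of the ground field.

\begin{defn}\label{def:Dn}
We say that $R$ satisfies {\it condition $D_n$ over $k$} if, for $0\le p\le n$,
the map $\Omega^p_{R/k}\to H^0_{cdh}(R,\Omega^p_{/k})$ is onto and
$H^q_{cdh}(R,\Omega^p_{/k})=0$ for all $q>0$.
\end{defn}

The next observation goes back to Ferrari \cite{Ferrari}.

\begin{lem}\label{lem:ferrari}
If $R$ is reduced, a torsion element of $\Omega^p_{R/k}$ pulls back to zero
along every $k$-algebra map from $R$ to a field. The torsion submodule is the
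kernel of $\Omega^p_{R/k}\to H^0_{cdh}(R,\Omega^p_{/k})$.
\end{lem}

\begin{proof}
A torsion form pulls back to zero on a resolution of singularities. Every
point with values in a field $L$ lifts to the resolution over a finite
extension $L'$, and $\Omega^p_{L/k}$ injects into $\Omega^p_{L'/k}$. This
proves the first assertion. The second follows, since $\Spec(R)$ is
generically smooth and has a $cdh$-cover by smooth schemes.
\end{proof}

We use the following description of the groups $NK_q(R)=K_q(R[t])/K_q(R)$,
taken from \cite[0.1 and 4.4]{CHWW}. It rests on the $cdh$-descent theorem for
infinitesimal $K$-theory \cite[4.6]{CHSW}.

\begin{thm}[Corti\~nas-Haesemeyer-Walker-Weibel]\label{thm:CHWW}
There is an isomorphism $NK_q(R)\cong TK_q(R)\otimes t\Q[t]$, where $TK_q(R)$
is the direct sum of the groups
\begin{gather*}
\ker\bigl(\Omega^{q-1}_{R/\Q}\to H^0_{cdh}(R,\Omega^{q-1}_{/\Q})\bigr),\qquad
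\operatorname{coker}\bigl(\Omega^{q}_{R/\Q}\to
 H^0_{cdh}(R,\Omega^{q}_{/\Q})\bigr),\\
H^j_{cdh}(R,\Omega^{q+j}_{/\Q})\quad(j\ge1),
\end{gather*}
and, when $q\ge3$, of a summand of the Hochschild homology $HH_{q-1}(R/\Q)$.
Moreover, $R$ is $K_n$-regular if and only if $NK_q(R)=0$ for all $q\le n$.
\end{thm}

\begin{cor}\label{cor:KtoD}
If $R$ is $K_n$-regular with $n\ge1$, then $R$ is reduced and satisfies $D_n$
over $\Q$. If $n\ge2$, then $\Omega^1_{R/\Q}$ is also torsion-free.
\end{cor}

\begin{lem}\label{lem:field}
If $R$ satisfies $D_n$ over $k$, then it satisfies $D_n$ over $F$. If in
addition $R$ is reduced and $\Omega^1_{R/k}$ is torsion-free, then
$\Omega^1_{R/F}$ is torsion-free.
\end{lem}

\begin{proof}
On smooth $F$-schemes, and hence as a $cdh$-sheaf, the kernel of the
surjection $\Omega^p_{/k}\to\Omega^p_{/F}$ has a finite filtration with
quotients $\Omega^i_{F/k}\otimes_F\Omega^{p-i}_{/F}$, $1\le i\le p$. By
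induction on $p\le n$, this kernel has no higher cohomology. Thus
$H^q_{cdh}(R,\Omega^p_{/k})\to H^q_{cdh}(R,\Omega^p_{/F})$ is onto for all
$q\ge0$, and the first assertion follows.

If $R$ is reduced, then $R=H^0_{cdh}(R,\cO)$. Lift a torsion element of
$\Omega^1_{R/F}$ to $\Omega^1_{R/k}$. The image of the lift in
$H^0_{cdh}(R,\Omega^1_{/k})$ lies in $\Omega^1_{F/k}\otimes_FR$, so we can
change the lift to make this image zero. The lift is then torsion, and
therefore zero.
\end{proof}

The following lemma is a variant of the normality theorem of \cite{HW}.

\begin{lem}\label{lem:normal}
Let $F$ be algebraically closed, and let $X=\Spec(R)$ be reduced, of finite
type, and smooth outside a closed point $o$. If $R$ satisfies $D_0$ and
$\Omega^1_{R/F}$ is torsion-free, then $X$ is normal.
\end{lem}

\begin{proof}
Let $\nu:X'\to X$ be the normalization. A function on $X'$ taking the same
value at all points of $\nu^{-1}(o)$ defines an element of
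$H^0_{cdh}(X,\cO)$, so it belongs to $R$. If $\nu^{-1}(o)$ is one point, we
are done. Otherwise the completion of $R$ at $o$ is a fiber product
$R_1\times_FR_2$ of reduced local rings of positive dimension. Choose
$y_i\in\fm_{R_i}\setminus\fm_{R_i}^2$. The form $y_1\dd y_2$ vanishes on every
branch, but it has nonzero image in the differentials of the quotient
$F[y_1,y_2]/(y_1,y_2)^2$. Thus the completion of $\Omega^1_{R/F}$ has torsion,
a contradiction.
\end{proof}

Now let $X$ be a normal affine variety over an algebraically closed field $F$,
smooth outside a closed point $o$ with maximal ideal $\fm$. Choose a
projective resolution $Y\to X$ which is an isomorphism outside $o$, such that
$\fm\cO_Y=\cO_Y(-Z)$ for a divisor $Z$ whose support $D=Z_{red}$ has simple
normal crossings. Taking differentials over $F$, set
\begin{equation}\label{eq:MN}
\cN^p=\Omega^p_Y(\log D),\qquad \cM^p=\cN^p(-D).
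\end{equation}
The next formula is the $cdh$ version of Steenbrink's description of the
Du~Bois complex \cite{Steenbrink}.

\begin{lem}\label{lem:steenbrink}
For $p\ge1$ we have $H^q_{cdh}(X,\Omega^p_{/F})\cong H^q(Y,\cM^p)$, compatibly
with the pullback of K\"ahler forms.
\end{lem}

\begin{proof}
Since $\Omega^p_{o/F}=0$, descent for the abstract blow-up $Y\to X$ identifies
$\dR\Gamma_{cdh}(X,\Omega^p)$ with the homotopy fiber of
$\dR\Gamma(Y,\Omega^p)\to\dR\Gamma_{cdh}(D,\Omega^p)$. Now apply descent to
the closed cover of $D$ by its components $D_i$, and use the standard exact
sequence
\[
0\to\cM^p\to\Omega^p_Y\to\bigoplus_i\Omega^p_{D_i}\to
\bigoplus_{i<j}\Omega^p_{D_i\cap D_j}\to\cdots .\qedhere
\]
\end{proof}

\section{Leading terms of differential forms}\label{sec:lead}

We now fix the notation for this section and the next two. The field $F$ is
algebraically closed, and all differentials are taken over $F$. The variety
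$X$ is as in Lemma \ref{lem:steenbrink}, of dimension $d\ge2$. We let
$(R,\fm)$ be the henselization of $\cO_{X,o}$, and replace $Y$ by its base
change to $R$. The ring $R$ is a normal domain, with fraction field $K$.

Choose a subspace $V\subset\fm$ complementary to $\fm^2$, and elements
$x_1,\dots,x_d$ of $V$ which form a homogeneous system of parameters for
$\gr R=\bigoplus\fm^i/\fm^{i+1}$. They generate a reduction of $\fm$, so they
generate $\cO_Y(-Z)$. Let $S=F[x_1,\dots,x_d]$, let $P$ be the henselization
of $S$ at the origin, and let $K'$ be the fraction field of $P$. Then $R$ is
finite over $P$, and we set $e=[K:K']$.

By a {\it constant $p$-form} we mean an $F$-linear combination of forms
$\dd y_1\wedge\dots\wedge\dd y_p$ with $y_i\in V$. Constant forms generate
$\Omega^p_R$, and we may also regard them as forms on the tangent cone
$\Spec(\gr R)$. If $z$ is a local equation of $Z$ and $y=uz$ lies in $\fm$,
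then $\dd y=z(\dd u+u\,\dd z/z)$. It follows that
\begin{equation}\label{eq:order}
\Omega^p_R\ \text{ maps into }\ H^0\bigl(Y,\cN^p(-pZ)\bigr).
\end{equation}

Let $\Delta$ be a component of $D$, with function field $F(\Delta)$, and let
$t$ be one of the $x_i$ which generates $\cO_Y(-Z)$ at the generic point of
$\Delta$. There is a map of graded rings
\[
\gr R\longrightarrow A_\Delta=\bigoplus_{m\in\Z}\cO_Y(-mZ)\otimes F(\Delta)
 =F(\Delta)[t,t^{-1}].
\]
The residue of $\dd t/t$ along $\Delta$ is a positive integer, so
$\cN^1\otimes F(\Delta)$ is the direct sum of $\Omega^1_{F(\Delta)}$ and
$F(\Delta)\,\dd t/t$. This identifies $\cN^p(-mZ)\otimes F(\Delta)$ with the
part of $\Omega^p_{A_\Delta}$ of weight $m$, where $t$ and $\dd t$ have weight
$1$. The image of a section of $\cN^p(-mZ)$ under this identification is its
{\it leading term} of weight $m$ along $\Delta$. By the formula for $\dd y$
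above, the leading term of weight $p$ of a constant $p$-form is its pullback
from the tangent cone. In particular it is closed.

We call $\Delta$ {\it horizontal} if
$(x_1:\dots:x_d):\Delta\to\bP^{d-1}$ is dominant. Let $A$ be the product of
the $A_\Delta$ over the horizontal components, so that sections of
$\cN^p(-mZ)$ have leading terms in $\Omega^p_A$. The ring $A$ is finite
\'etale over the ring $Q$ obtained from $S$ by inverting all nonzero
homogeneous elements. Hence the $\dd x_I$ with $|I|=p$ form an $A$-basis of
$\Omega^p_A$.

\begin{lem}\label{lem:horizontal}
If the leading term of a constant $p$-form $\alpha$ vanishes in $\Omega^p_A$,
then $\alpha$ is a section of $\cM^p(-pZ)$.
\end{lem}

\begin{proof}
The scheme $\Proj(\gr R)$ has pure dimension $d-1$ and is finite over
$\bP^{d-1}$, and $D$ maps onto it. So each of its components is dominated by a
horizontal component of $D$. Since we are in characteristic $0$, it follows
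that $\alpha$ is a torsion form on the reduced tangent cone. By Lemma
\ref{lem:ferrari}, its leading term vanishes along every component of $D$.
Thus the section $\alpha$ of the vector bundle $\cN^p(-pZ)$ vanishes on $D$.
\end{proof}

We shall compute in the graded-commutative algebra
$\Omega^*_A\otimes\Lambda^*$, in which the $\dd x_i$ and the $\xi_i$ are odd.
It carries the odd derivations $\dd$, $\partial_i=\partial/\partial\xi_i$ and
$\iota_i$ (contraction with $\partial/\partial x_i$), as well as the Euler
contraction $\iota=\sum x_i\iota_i$. The $\partial_i$ anticommute with $\dd$
and with $\iota$, and
\begin{equation}\label{eq:euler}
\dd\iota+\iota\dd=m\quad\text{on forms of weight }m.
\end{equation}

\begin{lem}\label{lem:lefschetz}
Let $1\le p\le d/2$, and let $T\in\Omega^p_A\otimes\Lambda^p$ be a Koszul
cocycle whose entries are closed forms of weight $p$. Then $T=0$.
\end{lem}

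\begin{proof}
Set $\omega=\dd\varepsilon=\sum\dd x_i\,\xi_i$ and
$\omega^*=\sum\partial_i\iota_i$. These are the usual Lefschetz operators on
an exterior algebra with $2d$ generators: they generate an action of
$\mathfrak{sl}_2$, with $[\omega,\omega^*]=r-d$ in total degree $r$.
Differentiating $\varepsilon T=0$ gives $\omega T=0$. A nonzero vector killed
by $\omega$ has $r\ge d$, and if $r=d$ it is also killed by $\omega^*$. As
$2p\le d$, we get $\omega^*T=0$. Therefore
$0=\omega^*(\varepsilon T)=\varepsilon\,\omega^*T-\iota T=-\iota T$, and
$pT=0$ by \eqref{eq:euler}.
\end{proof}

Finally, we record the description of $A$ in terms of lattices. Let
$\cO'\subset K'$ be the valuation ring of the order function of $P$; it has
uniformizer $x_1$. Let $\cO_K$ be its integral closure in $K$, and $J$ the
Jacobson radical of $\cO_K$. The map from $Y$ to the blow-up of $\Spec(P)$ at
the closed point is proper and generically finite, so it is finite over the
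codimension one point with local ring $\cO'$. Hence $\cO_K$ is the semilocal
ring of $Y$ at the generic points of the horizontal components, and
$A=(\cO_K/J)[x_1,x_1^{-1}]$. By Nakayama's lemma,
\begin{equation}\label{eq:lattice}
\cL^p:=\cN^p(-pZ)\otimes\cO_K=\bigoplus_{|I|=p}\cO_K\,\dd x_I
\ \subset\ \Omega^p_K .
\end{equation}

\section{Duality for forms of middle degree}\label{sec:duality}

Set $a=\lfloor d/2\rfloor$ and $b=\lceil d/2\rceil$, so that $a+b=d$ and
$1\le a\le b<d$. Write $M^p=H^0(Y,\cM^p)$. Our goal in this section is to
compute the $b$-forms on the tangent cone (Proposition \ref{prop:G}), under
the following assumption.

\begin{hyp}\label{hyp}
For $p=a$ and $p=b$, the map $\Omega^p_R\to M^p$ is onto, and
$H^q(Y,\cM^p)=0$ for $q>0$.
\end{hyp}

The wedge product $\cM^p\otimes\cN^{d-p}\to\cM^d=\Omega^d_Y$ is a perfect
pairing. We trivialize $\Omega^d_P$ by $\dd x_1\wedge\dots\wedge\dd x_d$ and
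apply Grothendieck duality to the projective morphism $Y\to\Spec(P)$. For
$p\in\{a,b\}$ this gives
\begin{equation}\label{eq:duality}
N^p:=\dR\Gamma(Y,\cN^p)\simeq\dR\!\Hom_P(M^{d-p},P).
\end{equation}
Over $K'$ this is the perfect pairing
\[
\langle\alpha,\beta\rangle=
\Tr_{K/K'}\bigl(\alpha\wedge\beta\,/\,\dd x_1\wedge\dots\wedge\dd x_d\bigr).
\]
By \eqref{eq:duality}, $N^p$ is represented by a bounded complex of free
$P$-modules in degrees $\ge0$. Consequently
\begin{equation}\label{eq:depthN}
\Ext^j_P(F,N^p)=H^j_x(N^p)=0\qquad\text{for }j<d,\ p\in\{a,b\}.
\end{equation}
Recall that $\Ext^j_P(F,M)=H^j(x;M)$ for every $P$-module $M$.

\begin{lem}\label{lem:surj}
For $p\in\{a,b\}$ and $j<d$, the map $H^j(x;M^p)\to H^j_x(M^p)$ is onto.
\end{lem}

\begin{proof}
There is a distinguished triangle $C\to M^p\to N^p\to C[1]$, where
$C[1]=\dR\Gamma(D,\cN^p|_D)$. Because $D$ is reduced, $D\to\Spec(P)$ factors
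through $\Spec(F)$, and $C$ is a direct sum of shifts of $F$. So
$\Ext^j_P(F,C)\to H^j_x(C)$ is onto. By \eqref{eq:depthN},
$H^j_x(C)\to H^j_x(M^p)$ is onto as well.
\end{proof}

\begin{lem}\label{lem:depth}
We have $H^j_x(M^a)=0$ for $j\le a$, and $H^j_x(M^b)=0$ for $j<b$.
\end{lem}

\begin{proof}
Let $p\in\{a,b\}$. As $M^p$ is torsion-free, we may assume that $j\ge1$. By
Lemma \ref{lem:surj}, a class in $H^j_x(M^p)$ is represented by a Koszul
cocycle $T=\sum T_I\xi_I$. We claim that each $T_I$ is a section of
$\cM^p(-jZ)$.

If $j<p$, this follows from \eqref{eq:order}, since $pZ\ge jZ+D$. The
remaining case is $j=p=a$. Write $T_I=\alpha_I+\beta_I$ with $\alpha_I$ a
constant form and $\beta_I\in\fm M^p$. By \eqref{eq:order}, $\beta_I$ is a
section of $\cN^p(-(p+1)Z)\subset\cM^p(-pZ)$. So the leading terms of the
$\alpha_I$ form a Koszul cocycle of closed forms of weight $p$. They vanish by
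Lemma \ref{lem:lefschetz}, and the claim follows from Lemma
\ref{lem:horizontal}.

Now $Y$ is covered by the open sets $Y_i$ on which $x_i$ generates
$\cO_Y(-Z)$. By the claim, $(T_I/x_I)$ is a \v Cech $(j-1)$-cocycle for this
cover with values in $\cM^p$. Thus our class lies in the image of the
composite
\[
H^{j-1}(Y,\cM^p)\to H^{j-1}(Y-D,\cM^p)\to H^j_x(M^p).
\]
This composite is zero: for $j\ge2$ by Hypothesis \ref{hyp}, and for $j=1$ by
the definition of $M^p$.
\end{proof}

For $0\le j\le d$, let $E_j$ be the $j$-th syzygy of the $P$-module $F$ in the
Koszul resolution. Thus $E_d=P$, and a homomorphism $E_j\to M$ is the same as
a Koszul $j$-cocycle with entries in $M$. For $i<d$, the module $H^i_x(E_j)$
is $F$ if $i=j$, and zero otherwise. For $2\le j\le d-1$ we have
$\Hom_P(E_j,P)\cong E_{d+1-j}$.

We need the following structure theorem. Let $M$ be a finitely generated
$P$-module of dimension $d$ such that $\Ext^j_P(F,M)\to H^j_x(M)$ is onto for
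all $j<d$. Then $M$ is a Buchsbaum module, by the criterion of St\"uckrad and
Vogel \cite[I.2.10]{SV}. By Goto's theorem \cite[1.1]{Goto}, $M$ is therefore
a direct sum of copies of $E_0,\dots,E_d$.

\begin{prop}\label{prop:structure}
The trace pairing identifies $M^b$ with $\Hom_P(M^a,P)$. There are integers
$f,h\ge0$, with $h=0$ if $d$ is even, such that both $M^a$ and $M^b$ are
isomorphic to $P^f\oplus E_b^h$ as $P$-modules.
\end{prop}

\begin{proof}
By Lemma \ref{lem:depth}, $H^1_x(M^b)=0$; note that $b=1$ only when $a=b$. By
\eqref{eq:duality}, $M^b$ is a submodule of finite colength in the
torsion-free module $H^0(N^b)=\Hom_P(M^a,P)$. So the two are equal.

By Lemma \ref{lem:surj} and the structure theorem, $M^a$ is a sum of modules
$E_j$, and by Lemma \ref{lem:depth} only indices $j>a$ occur. Suppose that
$E_j$ occurs, with $j<d$. Then $E_{d+1-j}$ is a summand of $M^b$, so
$H^{d+1-j}_x(M^b)\ne0$. Since $d+1-j\le b$, Lemma \ref{lem:depth} forces
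$a\ne b$ and $d+1-j=b$. That is, $d$ is odd and $j=b$.
\end{proof}

By \eqref{eq:order} we have $M^p\subset\cL^p$ for $p\in\{a,b\}$. Duality
shows that this bound is attained.

\begin{prop}\label{prop:lattice}
The module $M^b$ generates $\cL^b$ over $\cO'$, and $J=x_1\cO_K$.
\end{prop}

\begin{proof}
We first show that every summand $E_b$ of $M^a$ is contained in $x_1\cL^a$.
Here $d$ is odd and $b=a+1$. The inclusion $E_b\to M^a$ is given by a cocycle
$T\in M^a\otimes\Lambda^b$. Multiplication by $\dd x_l$ maps $\cN^a$ into
$\cM^b$. So $\dd x_l:M^a\to M^b$ factors through $N^a$ in the derived category
of $P$, and by \eqref{eq:depthN} it induces zero on $\Ext^b_P(F,-)$. Hence
$\dd x_l\wedge T$ is a coboundary, and
\[
\dd x_l\wedge T_I\in(x)M^b\subset x_1\cL^b\qquad\text{for all $l$ and $I$.}
\]
Since $a<d$, \eqref{eq:lattice} shows that $T_I\in x_1\cL^a$, as required.

Now let $d$ be arbitrary, and let $\beta\in x_1^{-1}J\cL^b$. We have
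$\Tr(J)\subset x_1\cO'$, because $J$ acts nilpotently on $\cO_K/x_1\cO_K$.
Thus the functional $\langle-,\beta\rangle$ maps $\cL^a$ into $\cO'$, and
$x_1\cL^a$ into $x_1\cO'$. Consider its restriction to
$M^a\cong P^f\oplus E_b^h$. On a free summand it is an $\cO'$-multiple of a
$P$-valued functional. On a summand $E_b$ it is given by a cocycle
$u\in x_1\cO'\otimes\Lambda^b$, and $u=\varepsilon\,(\partial_1u/x_1)$ is an
$\cO'$-linear combination of the $P$-valued cocycles $\varepsilon\xi_I$.
So $\langle-,\beta\rangle$ lies in $\cO'\cdot\Hom_P(M^a,P)$, which means that
$\beta\in\cO'M^b$. We have proved the first of the inclusions
\[
x_1^{-1}J\cL^b\subset\cO'M^b\subset\cL^b\subset x_1^{-1}J\cL^b .
\]
The other two are clear, so all three are equalities.
\end{proof}

Let $B$ be the image of $\gr R$ in $A$, and let $G$ be the image of
$\Omega^b_B$ in $\Omega^b_A$, graded by weight. Let $\bar E_b$ be the $b$-th
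syzygy of the graded $S$-module $F$; it is generated in weight $b$.

\begin{prop}\label{prop:G}
The $Q$-algebra $A$ has rank $e$, and $G\cong S(-b)^f\oplus\bar E_b^h$ as a
graded $S$-module.
\end{prop}

\begin{proof}
The first assertion holds because $J=x_1\cO_K$ and $\cO_K$ is free of rank $e$
over $\cO'$. Set $G'=\bigoplus_{m\ge b}(x)^{m-b}M^b/(x)^{m-b+1}M^b$. By
Proposition \ref{prop:structure}, $G'\cong S(-b)^f\oplus\bar E_b^h$. This is a
torsion-free $S$-module, whose rank is the rank $e\binom db$ of $M^b$ over
$P$. Taking leading terms defines a graded map $G'\to\Omega^b_A$. By
Proposition \ref{prop:lattice}, $G'\otimes_SQ\to\Omega^b_A$ is onto. Both
sides are free $Q$-modules of rank $e\binom db$, so $G'$ injects into
$\Omega^b_A$.

Elements of $\fm M^b$ have leading term zero in weight $b$, so injectivity
gives $\fm M^b=(x)M^b$. It follows that the image of $G'$ is a $B$-module. It
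is generated by the constant forms, and therefore equals $G$.
\end{proof}

\section{Differential forms on the tangent cone}\label{sec:cone}

We continue to assume Hypothesis \ref{hyp}. The purpose of this section is to
extract the following statement from Proposition \ref{prop:G}.

\begin{thm}\label{thm:cone}
We have $A=Q^e$. For every $\lambda\in F^e\subset A$ and every $I$ with
$|I|=b$, the form $\lambda\,\dd x_I$ is the image of a constant form.
\end{thm}

The Euler contraction gives an exact sequence of graded $S$-modules
\begin{equation}\label{eq:sharpflat}
0\to G^\sharp\to G\xrightarrow{\ \iota\ }G^\flat\to0,
\end{equation}
where $G^\flat=\iota G$ lies in the image of $\Omega^{b-1}_B$. If $\Proj(B)$
were smooth, the sheaves associated to $G^\sharp$ and $G^\flat$ would be its
sheaves of $b$-forms and $(b-1)$-forms. In that case the argument below shows
that $e=h^{b,b}\le h^{b-1,b-1}\le h^{0,0}$.

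We begin with three remarks. First, $G$ and $G^\flat$ vanish in weights $<b$.
The space $G_b$ consists of constant forms, which are closed, so by
\eqref{eq:euler} the map $\iota$ is injective on $G_b$. Thus $G^\sharp$
vanishes in weights $\le b$.

Second, by Proposition \ref{prop:G} and the Koszul resolution of $\bar E_b$,
\begin{equation}\label{eq:HG}
H^j_x(G)_m=0\quad\text{unless $(j,m)=(b,0)$, or $j=d$ and $m\le b-d$.}
\end{equation}

Third, $\dd$ maps $G^\flat[1/x_I]$ into $G[1/x_I]$ for every $I$. By
\eqref{eq:euler}, the map $\dd/m$ splits the sequence of \v Cech complexes of
\eqref{eq:sharpflat} in each weight $m\ne0$. Therefore
\begin{equation}\label{eq:split}
H^j_x(G)_m\cong H^j_x(G^\sharp)_m\oplus H^j_x(G^\flat)_m
\qquad\text{for }m\ne0.
\end{equation}

\begin{lem}\label{lem:sharp}
We have $H^j_x(G^\sharp)=0$ for $j\le b$, and $H^{b+1}_x(G^\sharp)_0$ has
dimension $e$.
\end{lem}

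\begin{proof}
Let $\cG$ be the coherent sheaf on $\bP^{d-1}=\Proj(S)$ associated to
$G^\sharp$. Its rank is $e\binom{d-1}b$, the rank over $Q$ of the kernel of
$\iota$ on $\Omega^b_A$. By the three remarks above,
\begin{equation}\label{eq:acyclic}
H^*(\bP^{d-1},\cG(m))=0\qquad\text{for }b-d+1\le m\le b,\ m\ne0.
\end{equation}
This gives $d-1$ roots of the Hilbert polynomial of $\cG$, which has degree
$d-1$. Its leading coefficient is determined by the rank, so
\[
\chi(\cG(m))=\frac{e}{b!\,(d-1-b)!}\prod_{i=1}^{b}(m-i)
\prod_{i=1}^{d-1-b}(m+i).
\]
In particular $\chi(\cG)=(-1)^be$.

Next we show that $H^q(\cG)=0$ for $q\ne b$. Consider the exact Koszul
complexes
\[
0\to\cG\to\cG(1)^d\to\cG(2)^{\binom d2}\to\cdots,\qquad
\cdots\to\cG(-2)^{\binom d2}\to\cG(-1)^d\to\cG\to0 .
\]
By the first, $H^q(\cG)$ vanishes if $H^{q+1-i}(\cG(i))=0$ for
$1\le i\le q+1$. By the second, it vanishes if $H^{q-1+i}(\cG(-i))=0$ for
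$1\le i\le d-q$. In view of \eqref{eq:acyclic}, the first condition holds for
$q<b$ and the second for $q>b$. It follows that
$H^{b+1}_x(G^\sharp)_0=H^b(\cG)$ has dimension $e$, and that
$H^j_x(G^\sharp)_0=0$ for $j\le b$. In nonzero weights the vanishing follows
from \eqref{eq:HG} and \eqref{eq:split}.
\end{proof}

We will use a standard fact about a graded module $N$ with $H^j_x(N)=0$ for
$j<b$. For such a module $H^j(x;N)=0$ for $j<b$, and $H^b(x;N)$ is the
submodule of $H^b_x(N)$ annihilated by $(x)$. Under this identification, a
$b$-cocycle with entries of weight $m$ gives a class of weight $m-b$.

\begin{cor}\label{cor:flat}
We have $H^{b-1}(x;G^\flat)=0$, and the space of cocycles in
$G^\flat_b\otimes\Lambda^b$ has dimension at least $e$.
\end{cor}

\begin{proof}
Consider the long exact sequence of \eqref{eq:sharpflat}. By \eqref{eq:HG} and
Lemma \ref{lem:sharp}, $H^j_x(G^\flat)=0$ for $j<b$. Since $H^{b+1}_x(G)_0=0$,
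the space $H^b_x(G^\flat)_0$ maps onto $H^{b+1}_x(G^\sharp)_0$, and has
dimension at least $e$. By \eqref{eq:split}, $H^b_x(G^\flat)$ is concentrated
in weight $0$, so it is annihilated by $(x)$ and equals $H^b(x;G^\flat)$.
\end{proof}

We now determine these cocycles. Put $\omega_I=\prod_{i\in I}(\dd x_i\,\xi_i)$.

\begin{lem}\label{lem:cocycles}
Let $T\in G_b\otimes\Lambda^b$, and suppose that $\iota T$ is a cocycle. Then
$T=\lambda\sum_{|I|=b}\omega_I$ for some $\lambda\in A$ of weight $0$ with
$\dd\lambda=0$.
\end{lem}

\begin{proof}
Write $U=\iota T$ and fix an index $l$. The element $\dd x_l\,U$ is a cocycle
in $G_{b+1}\otimes\Lambda^b$. Its class has weight $1$, so it vanishes by
\eqref{eq:HG}. Thus
\[
\dd x_l\,U=\varepsilon\eta,\qquad \eta\in G_b\otimes\Lambda^{b-1}.
\]
Applying $\iota$ to this equation gives $x_lU=-\varepsilon\,\iota\eta$.
Applying $\partial_l$ to $\varepsilon U=0$ gives
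$x_lU=\varepsilon\,\partial_lU=-\varepsilon\,\iota\partial_lT$. Hence
$\iota(\eta-\partial_lT)$ is a cocycle in $G^\flat_b\otimes\Lambda^{b-1}$. It
is a coboundary by Corollary \ref{cor:flat}, and so it is zero, because
$G^\flat_{b-1}=0$. As $\iota$ is injective on $G_b$, we get
$\eta=\partial_lT$, that is,
\[
\dd x_l\,U=\varepsilon\,\partial_lT .
\]
Applying $\partial_l$ once more gives $-\dd x_l\,\partial_lU=x_l\partial_lT$,
and therefore $\dd x_l\,\partial_lT=0$. This says that
$\dd x_l\wedge T_I=0$ whenever $l\in I$. It follows that
$T=\sum\lambda_I\omega_I$, with $\lambda_I\in A$ of weight $0$.

Let $|I'|=b-1$, and let $i\ne j$ be indices outside $I'$. The coefficient of
$\xi_j\xi_i\,\omega_{I'}$ in $\varepsilon\,\iota T=0$ is
$x_ix_j(\lambda_{I'\cup\{i\}}-\lambda_{I'\cup\{j\}})$. So the $\lambda_I$ all
have the same value $\lambda$. Finally, the entries of $T$ are closed, so
$\dd\lambda\wedge\dd x_I=0$ whenever $|I|=b$. Since $b<d$, this gives
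$\dd\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $s$ be the number of horizontal components; by Proposition \ref{prop:G} we
have $s\le e$. The elements of weight $0$ in $A$ with $\dd\lambda=0$ form the
algebra $F^s$. By Corollary \ref{cor:flat}, the elements $T$ considered in
Lemma \ref{lem:cocycles} form a space of dimension at least $e$, and that
lemma embeds this space in $F^s$. Hence $s=e$, so that $A=Q^e$, and every
$\lambda\in F^e$ occurs. The entries $\pm\lambda\,\dd x_I$ of the
corresponding $T$ lie in $G_b$.
\end{proof}

\section{Isolated singularities and Vorst's conjecture}

The results of the last three sections lead to the following criterion.

\begin{thm}\label{thm:local}
Let $X$ be a normal affine variety of dimension $d\ge2$ over an algebraically
closed field $F$ of characteristic $0$, smooth outside one closed point.
Suppose that, for $p=\lfloor d/2\rfloor$ and $p=\lceil d/2\rceil$, the map
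$H^0(X,\Omega^p_{X/F})\to H^0_{cdh}(X,\Omega^p_{/F})$ is onto and
$H^q_{cdh}(X,\Omega^p_{/F})=0$ for $q>0$. Then $X$ is smooth.
\end{thm}

We postpone the proof to the end of the section, and first derive the two
theorems of the introduction.

\begin{thm}\label{thm:cdh}
Let $R$ be reduced and essentially of finite type over a field $F$ of
characteristic $0$. Suppose that $R$ satisfies $D_n$ over a subfield $k$ of
$F$, with $n\ge1$, and that either $R$ is normal or $\Omega^1_{R/k}$ is
torsion-free. Then $R$ is regular in codimension $2n$.
\end{thm}

\begin{proof}
Suppose not, and localize at a generic point of the singular locus of height
$d\le2n$. Adjoining to $F$ lifts of a transcendence basis of the residue
field, we may assume that the residue field is finite over $F$. By Lemma
\ref{lem:field} we may take $k=F$. Now $R$ is the local ring at a closed point
of an affine $F$-scheme $X$ of finite type, which we may choose to be smooth
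at all other points. The hypotheses are local and hold at smooth points, so
they hold for $X$.

Extend scalars to the algebraic closure of $F$, and shrink $X$ so that it is
connected and has exactly one singular point. By assumption or by Lemma
\ref{lem:normal}, $X$ is normal. Hence it is a variety of dimension $d\ge2$.
Since $\lceil d/2\rceil\le n$, Theorem \ref{thm:local} shows that $X$ is
smooth, a contradiction.
\end{proof}

\begin{thm}\label{thm:K}
Let $R$ be a $K_n$-regular quasi-excellent $\Q$-algebra, where either
$n\ge2$, or $n=1$ and $R$ is normal. Then $R$ is regular in codimension $2n$.
In particular, $R$ is regular if $\dim(R)\le2n$.
\end{thm}

\begin{proof}
If $R$ is essentially of finite type over a field, combine Corollary
\ref{cor:KtoD} with Theorem \ref{thm:cdh}.

The general case follows by a standard reduction. Let $\fp$ be minimal among
the primes at which $R$ is not regular; we must show that its height exceeds
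$2n$. The ring $R$ is $K_1$-regular by \cite[2.1]{Vorst}, hence reduced, and
$R_\fp$ is $K_n$-regular by \cite[\S1]{Vorst}. Since the formal fibers of
$R_\fp$ are regular, its completion $\hat R$ is an isolated singularity, and
is normal if $R$ is. An isolated singularity over a field of characteristic
$0$ is algebraizable (\cite[3.8]{Artin}, \cite{Elkik}). That is, $\hat R$ is
the completion, at a maximal ideal, of an algebra $R'$ of finite type over a
coefficient field. We may assume that $R'$ is smooth at all other primes.

For each of the three rings $R_\fp$, $\hat R$ and $R'$, the complement of the
distinguished closed point is regular. By the localization theorem
\cite[7.4]{TT}, each ring is therefore $K_n$-regular exactly when $K_n$ with
supports in that point is invariant under polynomial extensions. By excision
\cite[7.1]{TT} for the flat maps $R_\fp\to\hat R\leftarrow R'$, these three
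conditions are equivalent. So $R'$ is $K_n$-regular, and $\dim(\hat R)>2n$ by
the first case.
\end{proof}

\begin{ex}\label{ex:sharp}
The cone over a smooth quadric of dimension $2n$ is normal, of dimension
$2n+1$. Its minimal exponent is $n+1$, so it satisfies $D_n$ by \cite{MOPW}.
Thus Theorem \ref{thm:cdh} is sharp for every $n$.

For $n=1$ this is the cone $R=\bar\Q[x,y,z,w]/(xy-zw)$ over $\bP^1\times\bP^1$.
The sheaves $\Omega^p(m,m)$ on $\bP^1\times\bP^1$ have no higher cohomology
for $m>0$, so by Lemma \ref{lem:steenbrink} we have $H^q_{cdh}(R,\Omega^p)=0$
for all $p\ge1$ and $q>0$. By Theorem \ref{thm:CHWW}, $R$ is $K_1$-regular.
Hence Theorem \ref{thm:K} is sharp for $n=1$. For $n\ge2$ we do not know
whether it is sharp. By Theorem \ref{thm:K} and \cite{Shen}, a singular
$K_2$-regular affine variety would have singular locus of codimension at least
$5$, and would not be a local complete intersection at any singular point.
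\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We use the notation of section \ref{sec:lead}. By Lemma \ref{lem:steenbrink}
and flat base change, Hypothesis \ref{hyp} holds, so Theorem \ref{thm:cone}
applies. Since $R$ is normal and $P$ is regular, purity of the branch locus
\cite[X.3.1]{SGA1} reduces us to showing that $R$ is \'etale over every height
one prime of $P$. Suppose that this fails over the prime $(g)$, and let
$\ell\in S$ be an irreducible factor of the initial form of $g$.

Let $y\in V$, and let $(y_1,\dots,y_e)$ be its image in $A=Q^e$. Each $y_i$
has weight $1$ and is integral over $S$, so it is a linear form in
$x_1,\dots,x_d$. Let $\delta(y)\in P$ be the discriminant of the
characteristic polynomial of $y$ over $K'$. Then $g$ divides $\delta(y)$, for
otherwise $R_{(g)}=P_{(g)}[y]$ would be \'etale over $P_{(g)}$. On the other
hand, $y/x_1$ lies in $\cO_K$, and $\cO_K/x_1\cO_K$ is the part of $A$ of
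weight $0$, by Proposition \ref{prop:lattice}. Reducing the characteristic
polynomial of $y/x_1$ modulo $x_1$, we see that the product
\[
\prod_{i<j}(y_i-y_j)^2
\]
is either zero or the initial form of $\delta(y)$. In both cases $\ell$
divides $y_i-y_j$ for some $i\ne j$.

Since $V$ is not a finite union of proper subspaces, a single pair $i\ne j$
works for all $y\in V$. Either $\ell$ is linear, or $y_i=y_j$ for all $y$. So
there is a hyperplane $H\subset\A^d$ through the origin on which $y_i=y_j$ for
all $y\in V$. The $i$-th and $j$-th components of any constant form then have
the same pullback to $H$. As $b\le d-1$, we can choose $I$ with $|I|=b$ such
that $\dd x_I$ has nonzero pullback to $H$. But by Theorem \ref{thm:cone}
there is a constant form whose $i$-th component is $\dd x_I$ and whose $j$-th
component is $0$. This contradiction shows that $R$ is \'etale over $P$, and
hence that $X$ is smooth.
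\end{proof}

\end{document}
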